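# Three-cycle covers, the inverse Galois problem, and the alternating closure of ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite group is a Galois group over ℚ if each of its composition factors is cyclic or alternating, other than $C_3$ and $A_6$. The same holds for every extension of a symmetric group by a solvable group. We also prove that the compositum of all alternating extensions of ℚ is pseudo algebraically closed and has free absolute Galois group. This answers a 1992 question of Fried and Völklein. Both proofs use covers of the line with 3-cycle inertia.

## 1. Introduction

Fried [Fr] determined the components of the Hurwitz spaces of covers with 3-cycle branching. Two arithmetic problems lie behind that work. One is to realize the nonsplit extensions of $A_n$ as Galois groups, beyond the spin cover. The other is an analogue for alternating groups of Shafarevich's freeness conjecture. We solve a large part of the first and all of the second.

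### 1.1. The inverse Galois problem

The main known results in this direction are the following; see [MM, Ch. IV] for a survey.

- Hilbert realized $S_n$ and $A_n$ over ℚ.
- Shafarevich realized all solvable groups, and solved split embedding problems with nilpotent kernel.
- Matzat solved embedding problems whose kernel has only composition factors $A_n$ with $n\ge5$, $n\ne6$.
- Mestre [Me] realized the spin covers of $A_n$, and Sonn [So] the central extensions of $S_n$.
- Neukirch [Ne] proved a local-global principle for solvable kernels. Its hypothesis excludes kernels of even order.
- Harpaz–Wittenberg [HW2] and Demeio [De] solved the Grunwald problem, up to the Brauer–Manin obstruction, for supersolvable and for solvable groups respectively.
- Noether's problem for $A_n$ has recently been solved [No].

These results leave a gap when a nonsplit, noncentral solvable layer lies below a nonsolvable quotient. The basic examples are the 2-Frattini covers of $A_n$ in Fried's modular towers [BF].

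**Theorem A.** *Let $G$ be a finite group with a normal subgroup $M$ such that:*

1. *every composition factor of $M$ is cyclic of order $\neq3$, or is $A_n$ with $n\ge5$, $n\ne6$;*
2. *$G/M$ has a solvable normal subgroup whose quotient is a (possibly trivial) product of symmetric groups.*

*Then, for every finite set $S$ of places of ℚ, there is a Galois extension of ℚ with group $G$ in which all places of $S$ split completely. The same conclusion holds if $G/N\cong A_6$ with $N$ solvable of order prime to 3.*

In particular, the following are Galois groups of totally real number fields:

- every group with the composition factors listed in (1);
- every group $G$ with a solvable normal subgroup $N$ such that $G/N\cong S_n$;
- every finite $p$-Frattini cover of $A_n$ with $p\ne3$. This includes the groups at all levels of the modular towers over the 3-cycle spaces of [Fr].

These groups also occur over every number field $K$. To see this, put in $S$, for each subfield $K'\neq\mathbb Q$ of $K$, a prime that does not split completely in $K'$.

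### 1.2. The alternating closure

A field is *pseudo algebraically closed* (PAC) if every geometrically integral variety over it has a rational point. For a set $I$ of positive integers, let $k^{\mathrm{alt},I}$ be the compositum of all Galois extensions of $k$ with group $A_n$, $n\in I$. Write $k^{\mathrm{alt}}$ when $I=\{5,6,\dots\}$. Let $G_k$ denote the absolute Galois group of $k$, and $\hat F_\omega$ the free profinite group of countably infinite rank.

Fried and Völklein [FV] presented $G_{\mathbb Q}$ as an extension of $\prod_nS_n$ by $\hat F_\omega$. They asked whether $\mathbb Q^{\mathrm{alt}}$ is PAC [FV, p. 476]. Fried returned to this question in [Fr, §5.2].

**Theorem B.** *Let $k$ be a Hilbertian field of characteristic 0, and suppose $I$ contains a multiple of every positive integer. Then $k^{\mathrm{alt},I}$ is PAC and Hilbertian. If $k$ is countable, then the absolute Galois group of $k^{\mathrm{alt},I}$ is $\hat F_\omega$, and there is also an exact sequence*
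$$1\to\hat F_\omega\to G_k\to\prod_{n\ge5}A_n\to1 .$$

This follows from a result about curves. Let $X$ be a smooth, projective, geometrically connected curve over $k$. Let $e(X)$ be the least positive degree of a divisor $\sum a_PP$ on $X$ such that $\prod\operatorname{disc}(k(P)/k)^{a_P}$ is a square. Thus $e(X)$ is the index of $X$ or twice the index, and $e(X)=1$ if $X(k)\neq\emptyset$.

**Theorem C.** *Let $k$ be any field of characteristic 0, and let $n$ be sufficiently large in terms of $X$. There is a $k$-morphism $f:X\to\mathbb P^1$ of degree $n$ whose arithmetic and geometric monodromy groups both equal $A_n$ if and only if $e(X)$ divides $n$. One can choose $f$ with 3-cycle inertia at every branch point other than $\infty$.*

Over ℂ, alternating covers were constructed by Magaard–Völklein [MV] on general curves and by Artebani–Pirola [AP] on all curves. Fried left their existence over ℚ open. He showed that in each even genus $g\ge2$ some curves over ℚ have no cover over ℚ with only odd ramification [Fr, §5.2.3]. We avoid this obstruction by placing all even ramification in one fibre.

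### 1.3. Dependence and limits

To my knowledge all three theorems are new. The proofs of Theorems B and C use only classical results.

Theorem A uses Demeio's theorem [De], a 2026 preprint, stated as (D) below. For extensions of $S_n$ by abelian groups, and of $A_n$ by abelian groups of order prime to 3, Borovoi's theorem [Bo] can replace (D). The realizations in Theorem A are not claimed to be regular, and I cannot remove the exceptions $C_3$ and $A_6$ in general.

We use throughout that a transitive permutation group generated by 3-cycles is alternating, and that one generated by transpositions is symmetric.

## 2. Proof of Theorem A

### 2.1. Three cited results

Call a smooth, geometrically integral ℚ-variety $V$ *good* if it has a smooth projective compactification $V^c$ that is rationally connected and whose rational points are dense in its Brauer–Manin set. Both sets may be empty. Goodness is independent of the compactification, and $\operatorname{Br}V^c$ is finite modulo constants.

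A scheme over a field is *split* if it has a nonempty geometrically integral open subscheme.

**(D)** (Demeio [De, Thm. 1.1].) *Every homogeneous space of $\mathrm{SL}_r$ over ℚ with finite solvable geometric stabilizers is good.*

**(HW)** (Harpaz–Wittenberg [HW1, Thm. 1.6], using work of Matthiesen; rational connectedness of the total space is [GHS].) *Let $V^c\to\mathbb P^1_{\mathbb Q}$ be a dominant morphism from a smooth, projective, geometrically integral variety. Suppose that the fibres over all but finitely many rational points are good, and that the fibre over every closed point of degree $>1$ is split. Then $V^c$ is good.*

**(M)** (Mestre [Me]; see also [Se, §9.3].) *Let $n\ge3$ be odd and let $F$ be a field of characteristic 0. For each monic $P\in F[x]$ of degree $n$ outside a proper Zariski-closed set, there is $Q\in F[x]$, prime to $P$ and of smaller degree, such that $P/Q:\mathbb P^1\to\mathbb P^1$ has 3-cycle inertia at every branch point.*

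**Lemma 2.1.** *Let $F$ have characteristic 0, and let $E$ be an étale $F$-algebra of degree $n\ge3$. There is a geometrically connected cover of $\mathbb P^1_F$ of degree $n$ with fibre $\operatorname{Spec}E$ over $0$ and 3-cycle inertia at every branch point.*

*Proof.* The characteristic polynomials of elements of $E$ are Zariski dense among monic polynomials of degree $n$. So (M) settles the case of odd $n$.

For even $n$, apply this to $E\times F$. We obtain $f=P/Q$ with geometric monodromy $A_{n+1}$, and a root $x_0\in F$ of $P$ corresponding to the factor $F$. Remove the diagonal component from the curve $f(x)=f(x')$, normalize, and project to the $x$-line. This cover is geometrically connected because $A_{n+1}$ is doubly transitive. Its inertia groups are subgroups of those of $f$, and its fibre over $x_0$ is $\operatorname{Spec}E$. Translate $x_0$ to $0$. ∎

### 2.2. The variety of lifts

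Let $1\to N\to G\to\Gamma\to1$ be an exact sequence of finite groups. Let $Y\to T$ be a $\Gamma$-torsor over a smooth, geometrically integral variety. Embed $G$ in $\mathrm{SL}_r(\mathbb Q)$ and put
$$W=Y\times\mathrm{SL}_r,\qquad V=W/G,$$
with $G$ acting diagonally. Then $W\to V$ is a $G$-torsor. The map $V\to T$ is smooth and surjective, and its fibres are homogeneous spaces of $\mathrm{SL}_r$ with geometric stabilizer $N$.

This standard construction parametrizes lifts. Let $L$ be a field, let $t\in T(L)$, and let $\rho_t:G_L\to\Gamma$ describe the fibre $Y_t$. The fibre of $W$ over a point of $V_t(L)$ gives a lift of $\rho_t$ to $G$. Every lift arises in this way, since $H^1(L,\mathrm{SL}_r)$ is trivial.

**Proposition 2.2.** *Suppose $N$ is solvable and $T$ is open in $\mathbb P^1_{\mathbb Q}$. Suppose that, at each closed point of $\mathbb P^1$ of degree $>1$, the inertia group of $Y$ has order prime to $|N|$. Then $V$ is good.*

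*Proof.* Choose $V^c$ so that $V\to T$ extends to $V^c\to\mathbb P^1$. By (D) and (HW), it suffices to show that $V^c_b$ is split for each closed point $b$ of degree $>1$.

Let $K=\mathbb Q(b)$ and let $\pi$ be a uniformizer at $b$. A compatible system of roots of $\pi$ gives
$$G_{L((\pi))}=\hat{\mathbb Z}(1)\rtimes G_L$$
for every field $L\supseteq K$. Let $\rho:G_{K((\pi))}\to\Gamma$ describe $Y$ at $b$, and put $J=\rho(\hat{\mathbb Z}(1))$.

By Schur–Zassenhaus, $J$ lifts isomorphically to a subgroup $\tilde J\le G$, unique up to conjugation by $N$. Hence the map of normalizers $N_G(\tilde J)\to N_\Gamma(J)$ is surjective.

The restriction $\rho|_{G_K}$ takes values in $N_\Gamma(J)$. Form its variety of lifts for this surjection, and let $L$ be the function field of that variety. Then $K$ is algebraically closed in $L$, and the induced map $G_L\to N_\Gamma(J)$ lifts to $\psi:G_L\to N_G(\tilde J)$.

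The maps $\psi$ and $\hat{\mathbb Z}(1)\to J\cong\tilde J$ together define a homomorphism $G_{L((\pi))}\to G$. Indeed, the required conjugation relation is an identity in $\tilde J$, so it can be checked in $J$. This homomorphism lifts $\rho$. We obtain an $L((\pi))$-point of $V$ above the natural $L((\pi))$-point of $T$.

By properness this extends to an $L[[\pi]]$-point of $V^c$. Let $z$ be the image of the closed point. Then $\pi\notin\mathfrak m_z^2$, so $V^c_b$ is smooth at $z$. The component of the smooth locus of $V^c_b$ containing $z$ has an $L$-point. It is geometrically integral because $K$ is algebraically closed in $L$. ∎

The next lemma is the argument of Ekedahl and Colliot-Thélène that weak approximation implies Hilbert irreducibility. For a place $p$, let $\Omega_p$ be the image of $W(\mathbb Q_p)$ in $V(\mathbb Q_p)$. It is open.

**Lemma 2.3.** *Suppose $V$ is good and $Y$ is connected. Suppose some $v_0\in V^c(\mathbb Q)$ lies in the closure of $\Omega_p$ for every $p\in S$. Then there is a Galois extension of ℚ with group $G$ in which all places of $S$ split completely.*

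*Proof.* Fix finitely many representatives of $\operatorname{Br}V^c$ modulo constants. Choose a finite set $S_0\supseteq S\cup\{\infty\}$ such that they vanish on $V^c(\mathbb Q_p)$ for all $p\notin S_0$. For $p\in S_0$, choose a nonempty open set $O_p\subseteq V(\mathbb Q_p)$ on which they take the same values as at $v_0$. For $p\in S$ we may take $O_p\subseteq\Omega_p$.

By reciprocity, every adelic point whose components at $S_0$ lie in the $O_p$ belongs to the Brauer–Manin set. Let $B$ be the set of rational points lying in all the $O_p$. Since $V$ is good, $B$ is dense in $\prod_{p\in S'}V(\mathbb Q_p)$ for every finite $S'$ disjoint from $S_0$.

A set with this property is not thin [Se, Thm. 3.5.3]. Since $W$ is connected, the rational points of $V$ with disconnected fibre in $W$ form a thin set [Se, Prop. 3.3.1]. So some point of $B$ has connected fibre, and this fibre is the required extension. ∎

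### 2.3. Symmetric quotients

**Proposition 2.4.** *The conclusion of Theorem A holds if $N$ is solvable and $\Gamma=G/N$ is a possibly empty product $S_{n_1}\times\dots\times S_{n_l}$.*

*Proof.* We construct a family of covers that has rational branch points and degenerates to one with a completely split fibre. For $n\ge2$ put
$$P_n(x)=n\int_0^x\prod_{i=1}^{n-1}(\xi-s^i)\,d\xi\ \in\ \mathbb Q[s][x].$$
For $0\le j<n$, the coefficient of $x^{n-j}$ is
$$(-1)^j\frac{n}{n-j}\,s^{j(j+1)/2}\,(1+O(s)).$$
By the Newton polygon, $P_n$ has $n$ distinct roots in $\mathbb Q((s))$, namely $0$ and
$$\frac{n-i+1}{n-i}\,s^i\,(1+O(s)),\qquad 1\le i<n .$$
It follows that the critical value $P_n(s^i)$ has $s$-adic valuation $i+\sum_{j=1}^{n-1}\min(i,j)$. This increases strictly with $i$. So the critical values are distinct nonzero elements of $\mathbb Q[s]$.

Choose $\lambda_1,\dots,\lambda_l\in\mathbb Q^*$ so that the polynomials $\lambda_jP_{n_j}$ have pairwise disjoint sets of critical values. Let $T\subset\mathbb A^2_{s,t}$ be the complement of the graphs of all these critical values. Let $Y\to T$ be the $\Gamma$-torsor that orders the roots of each polynomial $\lambda_jP_{n_j}(x)-t$.

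Over $\overline{\mathbb Q(s)}$, the monodromy group on the $t$-line is generated by transpositions, each lying in one factor of $\Gamma$. It is transitive on the roots of each polynomial. Hence it equals $\Gamma$, and $Y$ is connected.

The map $s:V\to\mathbb A^1$ is smooth and surjective, with geometrically integral fibres. For $s_0\in\mathbb Q$, the complement of $T_{s_0}$ in $\mathbb P^1$ consists of rational points, so $V_{s_0}$ is good by Proposition 2.2. Applying (HW) to a compactification of the map $s$ shows that $V$ is good.

Finally, taking $t=0$ gives a $\mathbb Q((s))$-point of $Y$, hence of $W$. Choose a smooth projective compactification $W^c$ mapping to $V^c$. By properness, $W^c$ has a rational point $w_0$. By the implicit function theorem, $w_0$ is a limit of points of $W(\mathbb Q_p)$ for every $p$. Lemma 2.3 applies to the image of $w_0$. ∎

### 2.4. Alternating composition factors

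We prove Theorem A by induction on $|G|$. If $M$ is solvable, Proposition 2.4 applies. Otherwise let $N$ be the solvable radical of $M$, and put $\Gamma=G/N$. By hypothesis (1), $|N|$ is prime to 3.

*Step 1: a smaller group.* Let $A$ be a minimal normal subgroup of $\Gamma$ contained in $M/N$. Then $A\cong A_n^m$ with $n\ge5$ and $n\ne6$, so
$$\operatorname{Aut}(A)=S_n\wr S_m=A\rtimes C,\qquad C=\langle(1\,2)\rangle\wr S_m .$$
Let $\alpha:\Gamma\to\operatorname{Aut}(A)$ be the conjugation action, and put $\Gamma_0=\alpha^{-1}(C)$. Then $\Gamma=A\rtimes\Gamma_0$.

Let $H$ be the preimage of $\Gamma_0$ in $G$. We have
$$H/(H\cap M)\cong G/M,\qquad (H\cap M)/N\cong(M/N)/A.$$
So $H$ is a smaller group satisfying the hypotheses. By induction there is a surjection $\psi:G_{\mathbb Q}\to H$ that is trivial on the decomposition groups at $S$. Let $\bar\psi:G_{\mathbb Q}\to\Gamma_0$ be its reduction modulo $N$.

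*Step 2: a 3-cycle cover through $\bar\psi$.* By minimality of $A$, the map $\alpha\bar\psi:G_{\mathbb Q}\to S_n\wr S_m$ permutes the $m$ factors transitively. It therefore corresponds to a number field $F$ of degree $m$ and an étale $F$-algebra $E$ of degree $n$. Let $Z\to\mathbb P^1_F$ be the cover that Lemma 2.1 gives for $E$.

Change coordinates, fixing $0$, so that $\infty$ is not a branch point. Then multiply the coordinate by a general $\lambda\in F^*$. Distinct embeddings $F\to\bar{\mathbb Q}$ are linearly independent, so the $m$ conjugate covers now have pairwise disjoint branch loci. Let $T\subset\mathbb P^1_{\mathbb Q}$ be the complement of the union of these loci.

The point $0$ gives a decomposition $\pi_1(T)=\pi_1(T_{\bar{\mathbb Q}})\rtimes G_{\mathbb Q}$. The tower $Z\to\mathbb P^1_F\to\mathbb P^1_{\mathbb Q}$ gives a homomorphism
$$\beta:\pi_1(T)\to S_n\wr S_m,\qquad\beta|_{G_{\mathbb Q}}=\alpha\bar\psi .$$
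Each inertia generator maps to a 3-cycle in a single factor, and each conjugate cover is connected. Hence $\beta(\pi_1(T_{\bar{\mathbb Q}}))=A$.

Define $\phi:\pi_1(T)\to A\rtimes\Gamma_0=\Gamma$ to be $\beta$ on $\pi_1(T_{\bar{\mathbb Q}})$ and $\bar\psi$ on $G_{\mathbb Q}$. The equality $\beta|_{G_{\mathbb Q}}=\alpha\bar\psi$ shows that $\phi$ is a homomorphism. It is surjective, so it defines a connected $\Gamma$-torsor $Y\to T$.

*Step 3: lifting.* The inertia groups of $Y$ have order dividing 3, so $V$ is good by Proposition 2.2. The lift $\psi$ of $\bar\psi$ gives a rational point $v_0\in V$ over $0$, and $v_0\in\Omega_p$ for all $p\in S$. Lemma 2.3 completes the induction.

The condition $n\ne6$ was used only to ensure that $\alpha(\Gamma)\subseteq S_n\wr S_m$. This also holds when $\Gamma=A=A_6$, where $H=N$ is solvable. That proves the last assertion of Theorem A. ∎

## 3. Proof of Theorem C

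For an étale algebra $E$ over a field, let $\operatorname{disc}E$ be the determinant of its trace form modulo squares. It is multiplicative in direct products. It is trivial exactly when the Galois group acts on the geometric points by even permutations. For a divisor $D=\sum a_PP$, put
$$\operatorname{disc}D=\prod_P(\operatorname{disc}k(P))^{a_P}\in k^*/k^{*2}.$$

If $f$ has arithmetic monodromy $A_n$, then an unramified rational fibre has degree $n$ and trivial discriminant. Hence $e(X)\mid n$.

For the converse we look for $f$ with $df=s^2\,dx$. Integrating a square is the device of Hilbert, Mestre and Artebani–Pirola. On a curve of positive genus, exactness imposes quadratic equations on $s$, and these must be solved over $k$. We choose a family of functions $s$ on which the equations become linear.

### 3.1. An auxiliary function

Fix a finite set $\Sigma$ of closed points supporting a divisor of degree $e(X)$ with trivial discriminant. Choose a $k$-morphism $x:X\to\mathbb P^1$ of even degree $\ell$, with ramification divisor $R$, such that:

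- $R$ is reduced and disjoint from $\Sigma$;
- $R\cup\Sigma$ lies in $X_0=x^{-1}(\mathbb A^1)$;
- $x$ is injective on the geometric points of $R\cup\Sigma$.

To find $x$, take a complete linear system of even degree $\ell\ge2g+3$, where $g$ is the genus. Effective divisors of degree at most 4 impose independent conditions on it. Consider its members containing a divisor of one of the forms
$$3P,\qquad 2P+2P',\qquad 2P+Q,\qquad Q+Q',$$
with $P,P'\in X(\bar k)$ and $Q,Q'\in\Sigma(\bar k)$ not necessarily distinct. They form a subset of codimension at least 2. A general pencil over $k$ avoids this subset and has no base points. Take a general member of that pencil as the fibre over $\infty$.

Call a divisor $D$ over $k$ *admissible* if it is nonzero, effective and reduced, lies in $X_0\setminus R$, and $x$ is injective on the geometric points of $R\cup D$. Every closed point in $\Sigma$ is admissible.

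**Proposition 3.1.** *There is $c_0\in k^*/k^{*2}$, depending only on $x$, with the following property. For every admissible $D$ and all sufficiently large*
$$n\equiv\ell+2\deg R+\deg D\pmod{2\ell},$$
*there is $f\in k(X)$ of degree $n$ such that:*

1. *$f$ has 3-cycle inertia at every finite branch point, and geometric monodromy $A_n$;*
2. *$k(x,f)=k(X)$;*
3. *the discriminant of $k(X)/k(f)$ is $c_0\operatorname{disc}D$ modulo squares.*

### 3.2. Proof of Proposition 3.1

Put $Z=R\cup D$ and $U=X_0\setminus Z$. Let $b\in k[x]$ be the monic separable polynomial whose roots are $x(Z(\bar k))$. The form $dx$ has no zeros on $U$, so $\partial=d/dx$ preserves $\mathcal O(U)$.

**Step 1: linear equations for exactness.** Choose $y\in\mathcal O(U)$ such that:

- $y-\dfrac1{x-x(P)}$ vanishes at $P$, for each $P\in Z(\bar k)$;
- $y(Q)=1$ at each $Q\in U(\bar k)$ with $b(x(Q))=0$.

Such a $y$ exists over $\bar k$ by the approximation theorem on the affine curve $X_0$. The conditions are affine and Galois invariant, so averaging the conjugates gives one over $k$. Note that $by$ is regular on $X_0$.

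For $h\in k[x]$ put
$$s_h=y+bh,\qquad\omega_h=s_h^2\,dx .$$
The function $s_h$ satisfies the same two conditions as $y$. Since $dx/(x-x(P))$ has a simple pole at $P$, we get
$$\omega_h-\frac{dx}{(x-x(P))^2}\quad\text{is regular at each }P\in Z(\bar k).\tag{1}$$
In particular, $\omega_h$ has no residues along $Z$.

Let $H$ be the space of regular 1-forms on $U$ with no residues along $Z$, modulo $d\mathcal O(U)$. It is finite-dimensional, and its formation commutes with extension of $k$. The polynomial form $b^2h^2dx$ is exact. Therefore
$$[\omega_h]=[y^2dx]+2[h\,by\,dx]\quad\text{in }H.\tag{2}$$

**Step 2: the equations are solvable.** We work over $\bar k$ and begin with an observation.

$(*)$ *If a function has a pole at exactly one point of an unramified fibre of $x$, then its $\ell$ conjugates over $\bar k(x)$ are linearly independent over $\bar k$.*

Indeed, view the conjugates as the Laurent expansions at the points of that fibre. In any linear relation, the expansion with the pole has coefficient zero. The Galois group preserves the space of relations and permutes the $\ell$ embeddings transitively. So every coefficient is zero.

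Since $D\ne0$, $(*)$ applies to $y$. In particular $k(x,y)=k(X)$.

**Lemma 3.2.** *For every nonzero $q\in\bar k[x]$, the map $\bar k[x]\to H\otimes\bar k$ given by $h\mapsto[h\,qby\,dx]$ is surjective.*

*Proof.* Put $w=qby$. Its conjugates are linearly independent over $\bar k$, so their Wronskian is nonzero. Hence $w,\partial w,\dots,\partial^{\ell-1}w$ is a basis of $\bar k(X)$ over $\bar k(x)$. As $\mathcal O(X_0)$ is a finite module over the polynomial ring, there is a nonzero $c\in\bar k[x]$ with
$$c\,\mathcal O(X_0)\subseteq\sum_{j<\ell}\bar k[x]\,\partial^jw .$$
Integration by parts gives
$$h\,\partial^jw\,dx\equiv(-1)^j(\partial^jh)\,w\,dx\pmod{d\mathcal O(U)}.$$
So the image of our map contains the class of every form in $c\,\mathcal O(X_0)\,dx$.

Now let $\omega$ represent any class in $H\otimes\bar k$. It has a formal primitive at every point of $X_0$, since its residues there vanish. Choose $\gamma\in\mathcal O(U)$ approximating these primitives to high order at the points of $Z$ and at the zeros of $c$. These points include all zeros of $c\,dx$ on $X_0$. Hence $\omega-d\gamma\in c\,\mathcal O(X_0)\,dx$. ∎

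Let $\Lambda\subseteq k[x]$ be the kernel of $h\mapsto[h\,by\,dx]$. By (2) and the case $q=1$ of the lemma,
$$\mathcal A=\{h\in k[x]:\omega_h\text{ is exact}\}$$
is a nonempty coset of $\Lambda$. The general case gives $\Lambda\otimes\bar k+q\,\bar k[x]=\bar k[x]$ for every nonzero $q$.

Write $\mathcal A_m$ and $\Lambda_m$ for the elements of degree at most $m$. For large $m$, $\mathcal A_m$ is an affine space over $k$ of dimension $m+1-\dim H$. For large $m$ we also have that
$$\Lambda_m\otimes\bar k\to\bar k[x]/(q)\ \text{ is onto for every monic quadratic }q.\tag{3}$$
Indeed, the $q$ for which surjectivity fails form a closed subset of $\mathbb A^2$. These subsets decrease with $m$ and have empty intersection, so they are eventually empty.

**Step 3: a general solution has 3-cycle inertia.** Fix a $k$-linear right inverse of $d:\mathcal O(U)\to d\mathcal O(U)$. For $h\in\mathcal A_m$, let $f_h$ be the resulting primitive of $\omega_h$. It depends polynomially on $h$.

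We claim that, for large $m$ and general $h\in\mathcal A_m$, the zeros of $s_h$ on $U$ are simple and $f_h$ takes distinct values at them. By the choice of $y$, these zeros lie where $b\ne0$. There are three ways the claim could fail.

*(a) A multiple zero $P$.* For fixed $P$ this has codimension 2 in $\mathcal A_m$, by (3) with $q=(x-x(P))^2$. The point $P$ varies in dimension 1.

*(b) Distinct zeros $P,Q$ with $x(P)=x(Q)$.* Then $y(P)=y(Q)$. Since $k(x,y)=k(X)$, there are only finitely many such pairs. For each of them, $s_h(P)=0$ is a nontrivial condition by (3).

*(c) Zeros $P,Q$ with $x(P)\ne x(Q)$ and $f_h(P)=f_h(Q)$.* Fix $P$ and $Q$. By (3), the equations $s_h(P)=s_h(Q)=0$ cut out an affine subspace of codimension 2, so of dimension $m-1-\dim H$. On this subspace, $f_h(P)-f_h(Q)$ is a polynomial function with quadratic part
$$v\longmapsto\int_{x(Q)}^{x(P)}(bv)^2\,dx .$$

The form $u\mapsto\int_{x(Q)}^{x(P)}u^2dx$ is nondegenerate on polynomials of degree at most $m+\deg b$. After an affine change of variable, its Gram matrix is a nonzero multiple of the Hilbert matrix $\bigl(1/(i+j+1)\bigr)$. Its totally isotropic subspaces therefore have dimension at most $(m+1+\deg b)/2$.

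For large $m$ this is less than $m-1-\dim H$, so the quadratic part above is nonzero. Thus (c) has codimension at least 3 for fixed $(P,Q)$, and the pair varies in dimension 2.

In each case the bad $h$ lie in a proper closed subset of $\mathcal A_m$, which proves the claim. A general $h$ also has degree exactly $m$, because $\dim\mathcal A_m>\dim\mathcal A_{m-1}$. As $k$ is infinite, we can choose such a general $h$ over $k$. Put $f=f_h$.

By (1), $f+1/(x-x(P))$ is regular at each $P\in Z(\bar k)$. So $f$ has simple poles on $D$ and double poles on $R$. For large $m$, the term $bh$ dominates $y$ at each point over $x=\infty$. At these points
$$f=a\,x^{\mu}\,(1+O(1/x)),\qquad\mu=2(m+\deg b)+1,$$
with the same constant $a\in k^*$. Hence
$$n=\deg f=\ell\mu+2\deg R+\deg D .$$
As $m$ varies, this takes all large values in the required congruence class.

We have $f^{-1}(\mathbb A^1)=U$ and $df=s_h^2dx$. By the claim, each ramified finite fibre contains exactly one ramification point, and its index is 3. The inertia groups over $\mathbb A^1$ generate the geometric monodromy group, which is therefore $A_n$. This proves assertion 1. Assertion 2 follows from $(*)$ applied to $f$.

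**Step 4: the discriminant.** By assertion 1, the discriminant of $k(X)/k(f)$ is a square in $\bar k(f)$. It is therefore represented by a constant $c\in k^*$. Put $u=1/f$. The map $k^*/k^{*2}\to k((u))^*/k((u))^{*2}$ is injective, so we may compute $c$ over $k((u))$.

Consider a pole of order $j$ with residue field $L$ and uniformizer $\pi$, where $f=\alpha\pi^{-j}(1+O(\pi))$. By Hensel's lemma, the completion of $k(X)$ there is
$$L((u))[T]/(T^j-\alpha u).$$
Group the poles of $f$ to write $k(X)\otimes_{k(f)}k((u))=E_D\times E_R\times E_\infty$.

- The poles on $D$ are simple, so $\operatorname{disc}E_D=\operatorname{disc}D$.
- At $P\in R$, the leading term of $f$ is that of $-1/(x-x(P))$. So the $k((u))$-algebra $E_R$ depends only on $x$.
- Let $E_0$ be the étale $k$-algebra of the fibre $x^{-1}(\infty)$. Then $E_\infty=E_0\otimes_kE'$, where $E'=k((u))[T]/(T^\mu-au)$. Since $\mu$ is odd and $\ell$ is even,
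$$\operatorname{disc}E_\infty=(\operatorname{disc}E_0)^\mu(\operatorname{disc}E')^\ell=\operatorname{disc}E_0 .$$

Thus $c=c_0\operatorname{disc}D$, where $c_0=\operatorname{disc}E_R\cdot\operatorname{disc}E_0$ depends only on $x$. The same equation shows that $c_0$ lies in $k^*/k^{*2}$. ∎

### 3.3. Making the discriminant a square

We now use fibres of the functions just constructed as the divisors $D$ for new functions. Work in the torsion abelian group $\mathbb Z/2\ell\times k^*/k^{*2}$, written additively, and put
$$\delta(D)=(\deg D,\operatorname{disc}D),\qquad\kappa=(\ell+2\deg R,\ c_0).$$
Call an element *movable* if, for every finite set $\Theta\subset\bar k$, it equals $\delta(D)$ for some admissible $D$ with $x(D)\cap\Theta=\emptyset$. A sum of admissible divisors with disjoint $x$-images is admissible. So the movable elements are closed under addition.

Let $D$ be admissible and let $f$ be given by Proposition 3.1. By assertion 2, the map $(x,f)$ is injective outside a finite set. Hence, for any given $\Theta$, all but finitely many rational fibres of $f$ are admissible and have $x$-image disjoint from $\Theta$. By assertion 3, all but finitely many have discriminant $c_0\operatorname{disc}D$. Therefore
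$$\kappa+\delta(D)\ \text{ is movable for every admissible }D.\tag{4}$$

The movable elements thus form a nonempty additively closed subset of a torsion group, hence a subgroup. In particular some admissible $D$ has $\delta(D)=0$, and (4) shows that $\kappa$ is movable. By (4) again, $\delta(D)$ is movable for every admissible $D$. Applying this to the points of $\Sigma$ shows that $(e(X),1)$ is movable.

Now suppose $e(X)\mid n$. Then $(n,1)-\kappa=\delta(D)$ for an admissible $D$, which we may choose to depend only on $n$ modulo $2\ell$. For large $n$, Proposition 3.1 gives $f$ of degree $n$ with geometric monodromy $A_n$ and square discriminant. Its arithmetic monodromy group is then $A_n$ as well. ∎

## 4. Proof of Theorem B

The deduction follows the plan of [Fr, §5.2]. It uses three standard facts.

1. An algebraic extension $L$ of an infinite field $k$ is PAC if every geometrically integral affine plane curve over $k$ has an $L$-point [FJ, Thm. 11.2.3].
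2. A proper finite separable extension of a Galois extension of a Hilbertian field is Hilbertian (Weissauer; [FJ, Thm. 13.9.1]).
3. A countable Hilbertian PAC field of characteristic 0 has absolute Galois group $\hat F_\omega$ [FV, Thm. A].

Let $C$ be a geometrically integral curve over $k$, with smooth projective model $X$. The set $I$ contains arbitrarily large multiples $n$ of $e(X)$. For such an $n$, take $f$ from Theorem C. Since $k$ is Hilbertian, infinitely many rational fibres of $f$ have splitting field with group $A_n$. Hence $C$ has a point over an $A_n$-extension of $k$. By fact 1, $k^{\mathrm{alt},I}$ is PAC.

Fix one $A_n$-extension $L_0/k$ with $n\in I$ and $n\ge5$. Let $L'$ be the compositum of all the other extensions defining $k^{\mathrm{alt},I}$. We claim that $L_0\not\subseteq L'$.

Take finitely many of these other extensions $L_1,\dots,L_j$. None contains $L_0$, so by simplicity each $G_{L_i}$ maps onto $\operatorname{Gal}(L_0/k)$. This group is perfect, so the iterated commutator of the $G_{L_i}$ also maps onto it. That commutator lies in $\bigcap_iG_{L_i}$, which proves the claim.

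Thus $k^{\mathrm{alt},I}=L'L_0$ is Hilbertian by fact 2. If $k$ is countable, fact 3 identifies its absolute Galois group with $\hat F_\omega$.

For the exact sequence, list the geometrically integral affine plane curves over the countable field $k$ as $C_1,C_2,\dots$. Choose integers $5\le n_1<n_2<\cdots$ and $A_{n_i}$-extensions $K_{n_i}/k$ with $C_i(K_{n_i})\ne\emptyset$. For every other $n\ge5$, choose any $A_n$-extension $K_n/k$; one exists by Hilbert's regular realization of $A_n$.

The groups $A_n$, $n\ge5$, are simple and pairwise nonisomorphic. So the compositum $K$ of the $K_n$ has Galois group $\prod_{n\ge5}A_n$. It is PAC by fact 1. It is a proper finite extension of the compositum of the $K_n$ with $n\ge6$, so it is Hilbertian by fact 2. By fact 3, $G_K\cong\hat F_\omega$. ∎
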